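\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}
\title[Uniqueness of self-similar profiles]{Uniqueness of Self-Similar Profiles for Smoluchowski's Coagulation Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{45K05, 45G10, 82C05}
\keywords{Smoluchowski equation, self-similar profile, Brownian kernel, uniqueness}

\begin{abstract}
Let $K$ be a homogeneous coagulation kernel of degree $\gamma<1$. Under an explicit convexity condition on $K$ we prove that the self-similar profiles of Smoluchowski's equation, which solve
$$x^2f(x)=(1-\rho)\int_0^x yf(y)dy+\int_0^x\!\!\int_{x-y}^{\infty}yK(y,z)f(y)f(z)\,dzdy,$$
are unique up to scaling. This covers profiles with finite mass ($\rho=1$) and with fat tails ($\rho<1$), and $K$ need not be close to a constant. The condition holds for Smoluchowski's Brownian kernel, the free molecular kernel and the sum kernels $x^\gamma+y^\gamma$, $0<\gamma<1$. For finite mass we also prove uniqueness for the product kernels $(xy)^{\alpha}$, $0<\alpha<1/2$.
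\end{abstract}

\maketitle

\section{Introduction}
This paper is about nonnegative solutions of
\begin{equation}\label{main}
x^2f(x)=(1-\rho)\int_0^x yf(y)dy+\int_0^x\!\!\int_{x-y}^{\infty}yK(y,z)f(y)f(z)\,dzdy
\end{equation}
for a.e. $x>0$. They are the self-similar profiles of Smoluchowski's equation
\begin{equation}\label{smol}
\partial_\tau n(x)=\frac12\int_0^xK(y,x-y)n(y)n(x-y)dy-n(x)\int_0^\infty K(x,y)n(y)dy,
\end{equation}
through $n=\sigma^{-1-\rho}f(x/\sigma)$ with $\sigma^{\rho-\gamma}=(\rho-\gamma)\tau$. The kernel is assumed to satisfy

\medskip
\noindent $(H1)$: $K\in C^2((0,\infty)^2)$ is positive, symmetric and homogeneous of degree $\gamma<1$, and $K(x,y)\le C(x^\alpha y^\beta+x^\beta y^\alpha)$ with $\alpha\le\beta<1$, $\alpha+\beta=\gamma$.
\medskip

Put $\rho_0=\max\{0,\beta,\gamma\}$ and let $\rho_0<\rho\le1$. A \emph{$\rho$-profile} is a measurable solution $f\ge0$ of (\ref{main}) such that
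\begin{equation}\label{class}
0<\int_0^1xf(x)dx+\int_1^\infty x^sf(x)dx<\infty\quad\mbox{for some } s>\rho_0 .
\end{equation}
This class contains the solutions with $\rho=1$ and finite mass $\int_0^\infty xf\,dx$. It also contains the fat-tailed solutions with $\rho<1$, which decay like $x^{-1-\rho}$. If $f$ is a $\rho$-profile, so is
\begin{equation}\label{scale}
f^\lambda(x)=\lambda^{1+\gamma}f(\lambda x),\qquad\lambda>0 .
\end{equation}
Whether there are any others is a long-standing question in coagulation theory, see \cite{BLL,NTV1,Lau}. We answer it under two more hypotheses. The first is a convexity condition, and the second concerns collisions with very small particles.

\medskip
\noindent $(H2)$: There are $p\le0\le q$ with $\gamma\le q\le\rho_0$ such that
$$SK\ge0,\qquad 2x\partial_xK+(1-p-q)K\ge0,\qquad\mbox{where } S:=(x\partial_x-p)(x\partial_x-q).$$

\noindent $(H3)$: One of the following holds:
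\begin{itemize}
\item[(a)] $K(x,1)\to\infty$ as $x\to0$;
\item[(b)] $\gamma>0$, $(p,q)=(0,\gamma)$, and $1-Cx^\eta\le K(x,1)\le1+x^\gamma$ on $(0,1]$ for some $\eta>0$.
\end{itemize}
\medskip
When $\{p,q\}=\{0,\gamma\}$, the inequality $SK\ge0$ simply says $\partial_x\partial_yK\le0$. A constant factor in $K$ can be absorbed into $f$, so the normalization in (b) is no restriction. Our main result is

\begin{thm}\label{thm1}
Let $K$ satisfy $(H1)$, $(H2)$, $(H3)$ and let $\rho_0<\rho\le1$. If $f_1$ and $f_2$ are $\rho$-profiles, then $f_1=f_2^\lambda$ a.e. for some $\lambda>0$. In particular, for $\rho=1$ there is at most one profile of any given mass.
\end{thm}

For $K=2$ all profiles can be computed by the Laplace transform, see Menon-Pego \cite{MP}. For non-solvable kernels, profiles of finite mass were constructed by Fournier-Lauren\c{c}ot \cite{FL1} and Escobedo-Mischler-Rodriguez Ricard \cite{EMR}. Fat-tailed profiles for singular kernels were constructed by Niethammer-Throm-Vel\'azquez \cite{NTV2}. The results of \cite{FL1} include

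\medskip
\emph{Theorem A: (Fournier-Lauren\c{c}ot) Let $K$ be $(x^{1/3}+y^{1/3})(x^{-1/3}+y^{-1/3})$, or $x^\gamma+y^\gamma$ with $0<\gamma<1$, or $(xy)^\alpha$ with $0<\alpha<1/2$. Then (\ref{main}) with $\rho=1$ has a nonnegative solution of any prescribed positive mass.}
\medskip

Much less is known about uniqueness. For continuous non-solvable kernels, the unconditional results of which we are aware are the following.

\medskip
\emph{Theorem B: For $\rho=1$ a profile of finite mass is determined by its mass if}
\begin{enumerate}
\item \emph{(Niethammer-Throm-Vel\'azquez \cite{NTV1}, Throm \cite{T1}, Ca\~nizo-Throm \cite{CT}) $K=2+\epsilon W$, where $W$ belongs to a suitable class of kernels of degree zero and $\epsilon$ is sufficiently small; or}
\item \emph{(Lauren\c{c}ot \cite{Lau}) $K=2(xy)^{-a}$ with $a>0$.}
\end{enumerate}
\medskip

Throm \cite{T2} obtained a perturbative result of the first type for fat tails. For kernels $x^\alpha y^\beta+x^\beta y^\alpha$ with $\alpha\le0\le\beta$, Ca\~nizo-Mischler \cite{CM} proved a conditional result: two profiles coincide if certain moments and data at the origin agree in addition to the mass. Theorem B does not reach the kernels of Theorem A. The next theorem shows that Theorem \ref{thm1} applies to the first two of them and to many others.

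\begin{thm}\label{thm2}
The following kernels satisfy $(H1)$, $(H2)$ and $(H3)$. Hence their $\rho$-profiles are unique up to (\ref{scale}) for every $\rho\in(\rho_0,1]$.
\begin{enumerate}
\item $(x^a+y^a)(x^{-b}+y^{-b})$ with $a\ge0$, $b>0$, $a+b\le1$. Here $\rho_0=a$.
\item $(x^{1/3}+y^{1/3})^2(x^{-1}+y^{-1})^{1/2}$. Here $\rho_0=2/3$.
\item $x^\alpha y^\beta+x^\beta y^\alpha$ with $-1\le\alpha<0\le\beta<1$, or with $\alpha\le\beta<0$ and $\beta\le1+2\alpha$. Here $\rho_0=\max\{\beta,0\}$.
\item $(x^a+y^a)^{\gamma/a}$ with $0<\gamma<1$, $a\ge\gamma$. Here $\rho_0=\gamma$.
\end{enumerate}
\end{thm}

The kernel in (1) with $a=b=1/3$ is the one Smoluchowski \cite{Smo} derived for Brownian coagulation. The kernel in (2) describes the free molecular regime. Their profiles are known in aerosol science as self-preserving size distributions and have been computed numerically since \cite{FW,LFPH}. The scaling hypothesis \cite{DE,Ley} predicts that the long time behavior of (\ref{smol}) is described by a universal profile. Uniqueness is necessary for this prediction. We do not address the convergence itself.

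The proof of Theorem \ref{thm1} is based on an idea of Lin-Zhang \cite{LZ} (see also \cite{LZ0}) for radial Liouville systems. The solution of their linearized system generated by scaling changes sign, but its weighted partial integrals are positive. They obtain uniqueness by deforming solutions within the class that has this positivity, until an extremal one is reached. The two problems are directly related: if $K=2$ and $\rho=1$, then $u(z)=\log\big(8\int_0^\infty xe^{-|z|^2x}f(x)dx\big)$ solves $\Delta u+e^u=0$ in $\mathbb R^2$.

In our setting the functions $f^\lambda$ are in general not ordered, but suitable weighted tail integrals of them are. For the Brownian kernel the right integral is
$$U_f(x)=\int_x^\infty\log(z/x)f(z)dz .$$
The main point is that under $(H2)$ these integrals obey a strong maximum principle (Lemma \ref{touch}). We then deform in $\lambda$, as in the sliding method of Berestycki-Nirenberg \cite{BN}. The duality between such integrals and generalized convex functions is classical \cite{KS}. Tail integrals of the difference of two solutions were used in \cite{FL3} to prove uniqueness for the Cauchy problem for (\ref{smol}).

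Product kernels of positive degree do not satisfy $(H2)$, and their profiles are expected to oscillate near the origin \cite{MNV}. For them we replace the maximum principle by an integral identity.

\begin{thm}\label{thm3}
Let $K=(xy)^\alpha$ with $0<\alpha<1/2$ and let $\rho=1$. Then any two profiles of finite mass are related by (\ref{scale}).
\end{thm}

\begin{rem}
Each kernel in Theorem A therefore has exactly one profile of each mass. Our arguments do not cover $x^\alpha y^\beta+x^\beta y^\alpha$ with $0<\alpha<\beta$.
\end{rem}

Section two collects elementary properties of profiles. Theorem \ref{thm1} is proved in section three, Theorem \ref{thm2} in section four and Theorem \ref{thm3} in section five. The appendix contains the proofs of the lemmas of section two.

\section{Preliminary results}

For a profile $f$ we write
$$M_k(f)=\int_0^\infty x^kf\,dx,\qquad F(t)=\int_t^\infty f\,dx,\qquad B(t)=\int_0^txf\,dx .$$
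Double integrals without limits are taken over $(0,\infty)^2$. For $t>0$ let
$$\Lambda_t(x,y)=\min\{x,t\}+\min\{y,t\}-\min\{x+y,t\}.$$
This is the length of $\{\tau\in(0,t);\ x>\tau,\ y>t-\tau\}$. Explicitly,
\begin{equation}\label{Lam}
\Lambda_t(x,y)=\left\{\begin{array}{ll}
\big(x-(t-y)_+\big)_+,& x\le t,\\[1mm]
\min\{y,t\},& x\ge t,
\end{array}\right.
\end{equation}
and therefore
\begin{equation}\label{Lambd}
0\le\Lambda_t(x,y)\le t^{-1}\min\{x,t\}\min\{y,t\}.
\end{equation}

\begin{lem}\label{pre1}
Let $K$ satisfy $(H1)$ and let $f$ be a $\rho$-profile. Then for every $t>0$ we have $F(t)>0$, $B(t)>0$ and
\begin{equation}\label{integ}
\rho\,tF(t)-(1-\rho)B(t)=\frac12\iint K(x,y)\Lambda_t(x,y)f(x)f(y)\,dxdy .
\end{equation}
\end{lem}

The second lemma describes $f$ near the origin. For the model kernels this behavior is known, see \cite{DE,FL2,EM,CM}.

\begin{lem}\label{pre2}
Let $K$ satisfy $(H1)$, $(H3)$ and let $f$ be a $\rho$-profile.
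\begin{itemize}
\item[(a)] In case (a), $\int_0^1x^{-N}f\,dx<\infty$ for every $N$.
\item[(b)] In case (b), $M_\gamma(f)<\infty$ and $\kappa:=1-\rho+M_\gamma(f)>1-\gamma$. Moreover $F(t)/e_\kappa(t)$ has a finite positive limit as $t\to0$, where $e_\kappa(t)$ is $t^{\kappa-1}$, $\log(1/t)$ or $1$ according as $\kappa<1$, $\kappa=1$ or $\kappa>1$.
\end{itemize}
\end{lem}

\section{Proof of Theorem \ref{thm1}}

Fix $s\in(\rho_0,\rho)$ such that (\ref{class}) holds for both $f_1$ and $f_2$. In this section a profile means a $\rho$-profile that satisfies (\ref{class}) with this $s$. Fix also $r\in(\rho_0,s)$ with $2r>s+\gamma$. Note that $(H3)$ forces $\alpha\le0$. Let $X$ be the space of measurable functions $g$ with
$$\|g\|:=\int_0^1x^{1+\alpha}|g|\,dx+\int_1^\infty x^r|g|\,dx<\infty .$$
By Lemma \ref{pre2} a profile has $M_k(f)<\infty$ for $\gamma\le k\le s$. Whenever $M_k(f)$ is finite,
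\begin{equation}\label{mom}
M_k(f^\lambda)=\lambda^{\gamma-k}M_k(f).
\end{equation}
With $k=\min\{1+\alpha,r\}>\gamma$ we have $\|f^\lambda\|\le M_k(f^\lambda)+M_r(f^\lambda)$. Hence profiles belong to $X$ and
\begin{equation}\label{unif}
\sup_{\lambda\ge1}\|f^\lambda\|<\infty .
\end{equation}

For $g,h\in X$ and $t>0$ we define
$$L_hg(t)=\rho\,t\int_t^\infty g\,dx-(1-\rho)\int_0^txg\,dx-\iint K(x,y)\Lambda_t(x,y)g(x)h(y)\,dxdy .$$
The integrals converge absolutely by $(H1)$ and (\ref{Lambd}). Since $K\Lambda_t$ is symmetric, (\ref{integ}) shows that any two profiles $f,\tilde f$ satisfy
\begin{equation}\label{diff}
L_h(f-\tilde f)\equiv0,\qquad h=\tfrac12(f+\tilde f).
\end{equation}

\subsection{The weighted tail integral.}
For $\zeta>0$ set
$$G(\zeta)=\zeta^q\int_1^\zeta\tau^{p-q-1}d\tau .$$
Thus $G(\zeta)=(\zeta^q-\zeta^p)/(q-p)$ if $p<q$, and $G(\zeta)=\log\zeta$ if $p=q=0$. It solves $SG=0$, $G(1)=0$, $G'(1)=1$. As $q<r$, every solution of $S\psi_0=0$ is $O(z^r)$ at infinity. For $g\in X$ we may therefore define the $C^1$ function
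$$U_g(x)=\int_x^\infty G(z/x)g(z)dz,\qquad x>0 .$$
The functions $z\mapsto G(z/t)$ and $z\mapsto zG'(z/t)$ span the kernel of $S$. Consequently
\begin{equation}\label{orth}
U_g(t)=U_g'(t)=0\quad\Longrightarrow\quad\int_t^\infty\psi_0\,g\,dz=0\ \mbox{ whenever } S\psi_0=0 .
\end{equation}

\begin{lem}\label{mono}
Let $f$ be a profile. Then $x^\gamma U_f(x)$ is positive and strictly decreasing, $U_f(x)=o(x^{-s})$ as $x\to\infty$, and $U_{f^\lambda}(x)=\lambda^\gamma U_f(\lambda x)$. In particular $U_{f^\lambda}(x)$ is strictly decreasing in $\lambda$ and tends to $0$ as $\lambda\to\infty$, locally uniformly in $x>0$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{mono}:} Since $q\ge\gamma$, the function $\zeta^{-\gamma}G(\zeta)$ is positive and strictly increasing for $\zeta>1$. We have
$$x^\gamma U_f(x)=\int_x^\infty(z/x)^{-\gamma}G(z/x)\,z^\gamma f(z)dz,$$
so the first assertion follows from $F>0$. The second follows from $G(\zeta)\le C\zeta^s$ for $\zeta\ge1$, and the third from a change of variables. The last statement is a consequence of these and $s>\gamma$. $\Box$

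\begin{lem}\label{origin}
For all $\lambda>0$, with at most one exception, $U_{f_1}-U_{f_2^\lambda}$ has no zero in some interval $(0,\delta]$, $\delta=\delta(\lambda)>0$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{origin}:} Let $g=f_1-f_2^\lambda$.

Case (a). For $z<x$ we have $|G(z/x)|\le C(x/z)^{1+|p|}$. By Lemma \ref{pre2},
$$U_g(x)=\int_0^\infty G(z/x)g(z)dz+O(x^N)\quad\mbox{as } x\to0,\mbox{ for every } N .$$
If $p<q$, the integral equals $(x^{-q}M_q(g)-x^{-p}M_p(g))/(q-p)$. So the conclusion holds unless $M_p(g)=M_q(g)=0$. One of $p,q$ differs from $\gamma$, so by (\ref{mom}) this happens for at most one $\lambda$.

If $p=q=0$, the integral equals $M_0(g)\log(1/x)+\int_0^\infty g\log z\,dz$, and the conclusion holds unless both coefficients vanish. For $\gamma\ne0$ the first vanishes for at most one $\lambda$. For $\gamma=0$ the second does, because $\int f_2^\lambda\log z\,dz=\int f_2\log z\,dz-M_0(f_2)\log\lambda$.

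Case (b). Let $F_i(t)=\int_t^\infty f_i\,dx$. Now $G(\zeta)=(\zeta^\gamma-1)/\gamma$, so
$$x^\gamma U_g(x)=\frac{M_\gamma(f_1)-M_\gamma(f_2)}{\gamma}-\int_0^xt^{\gamma-1}\big(F_1(t)-\lambda^\gamma F_2(\lambda t)\big)dt .$$
If $M_\gamma(f_1)\ne M_\gamma(f_2)$, the conclusion holds for every $\lambda$. Otherwise $f_1$ and $f_2$ have the same $\kappa$. Lemma \ref{pre2} then gives $c>0$, independent of $\lambda$, such that
$$\lim_{t\to0}\frac{\lambda^\gamma F_2(\lambda t)}{F_1(t)}=c\,\lambda^{\gamma-(1-\kappa)_+}.$$
The exponent is positive, so the limit equals $1$ for only one $\lambda$. For every other $\lambda$ the integrand above has a strict sign near $0$, and so does $U_g$. $\Box$

\subsection{Two maximum principles.}
The inequalities in $(H2)$ are used only in the next lemma.

\begin{lem}\label{touch}
Let $g,h\in X$ with $h\ge0$. Suppose that $U_g\ge0$ on $(0,\infty)$ and $U_g(t)=0$ for some $t>0$. Then
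\begin{equation}\label{touchineq}
L_hg(t)\le-\int_0^t(t-y)K(t-y,y)\,U_g(t-y)\,h(y)\,dy\le0 .
\end{equation}
\end{lem}

\noindent{\bf Proof of Lemma \ref{touch}:} Since $t$ is a minimum point, $U_g'(t)=0$ and (\ref{orth}) applies. If $\psi$ is $C^2$ on an interval with left end point $c>0$, variation of constants in $\log z$ gives
\begin{equation}\label{taylor}
\psi(z)=\psi_0(z)+\int_c^zG(z/x)\,S\psi(x)\frac{dx}x,\qquad S\psi_0=0 .
\end{equation}
If $\psi(c)=0$, then $\psi_0(z)=c\psi'(c)G(z/c)$. We use this on each side of $t$.

First let $\psi\in C^2[t,\infty)$ with $S\psi\ge0$ and $|\psi(z)|\le Cz^r$. By (\ref{taylor}) with $c=t$ and by (\ref{orth}),
$$\int_t^\infty\psi g\,dz=\int_t^\infty U_g(x)\,S\psi(x)\frac{dx}x\ge0 .$$
Fubini's theorem applies because the integrand in (\ref{taylor}) is nonnegative and $(\psi-\psi_0)|g|$ is integrable. We may take $\psi=-1$, for which $S\psi=-pq\ge0$. We may also take $\psi=K(\cdot,y)$. Thus
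\begin{equation}\label{right}
\int_t^\infty g\,dx\le0,\qquad\int_t^\infty K(x,y)g(x)dx\ge0\quad\mbox{for all } y>0 .
\end{equation}

Next let $0<c<t$ and $\psi\in C^2[c,t]$ with $\psi(c)=0$ and $S\psi\ge0$. By (\ref{orth}), $U_g(x)=\int_x^tG(z/x)g(z)dz$ for $x<t$. Hence (\ref{taylor}) gives
$$\int_c^t\psi g\,dz=c\psi'(c)U_g(c)+\int_c^tU_g(x)\,S\psi(x)\frac{dx}x\ge c\psi'(c)U_g(c).$$
We may take $\psi=x-c$ and $\psi=(x-c)K(x,y)$, since for $x\ge c$
\begin{align*}
S(x-c)&=(1-p)(1-q)x-pqc\ge0,\\
S\big((x-c)K\big)&=(x-c)SK+x\big(2x\partial_xK+(1-p-q)K\big)\ge0 .
\end{align*}
We obtain $\int_c^t(x-c)g\,dx\ge0$ and
\begin{equation}\label{left1}
\int_c^t(x-c)K(x,y)g(x)dx\ge cK(c,y)U_g(c)\ge0 .
\end{equation}
Letting $c\to0$, dominated convergence also gives
\begin{equation}\label{left2}
\int_0^txg\,dx\ge0,\qquad\int_0^txK(x,y)g(x)dx\ge0 .
\end{equation}

By (\ref{right}) and (\ref{left2}) the first two terms of $L_hg(t)$ are nonpositive. For the third term fix $y$ and split the integral in $x$ at $t$, using (\ref{Lam}). If $y\ge t$, then (\ref{right}) and (\ref{left2}) give $\int_0^\infty K\Lambda_t\,g\,dx\ge0$. If $y<t$, then (\ref{right}) and (\ref{left1}) with $c=t-y$ give
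$$\int_0^\infty K(x,y)\Lambda_t(x,y)g(x)dx\ge(t-y)K(t-y,y)U_g(t-y).$$
Multiplying by $h(y)$ and integrating, we obtain (\ref{touchineq}). $\Box$

\medskip

The second principle controls large $x$. It requires no information on the precise decay of the profiles.

\begin{lem}\label{infty}
For every $N>0$ there is $R>1$ with the following property. Let $g,h\in X$ satisfy $h\ge0$, $\|h\|\le N$, $L_hg\equiv0$, and $U_g(x)=o(x^{-s})$ as $x\to\infty$. If $U_g\ge0$ on $(0,R]$, then $U_g\ge0$ on $(0,\infty)$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{infty}:} Let $\omega(x)=x^{-1-s}$ for $x>1$ and $\omega(x)=0$ for $x\le1$. Then $\omega\in X$, $U_\omega>0$ everywhere, and
$$U_\omega(x)=\frac{x^{-s}}{(s-p)(s-q)},\qquad x\ge1 .$$
Let $t\ge1$, $a\in\{\alpha,\beta\}$ and $\phi\in X$. Considering $x\le1$, $1\le x\le t$ and $x\ge t$ separately, we find
$$\int_0^\infty x^a\min\{x,t\}|\phi|\,dx\le t^{(1+a-r)_+}\|\phi\| .$$
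By $(H1)$ and (\ref{Lambd}) the double integral in $L_h\omega(t)$ is therefore at most $CNt^\theta$, where
$$\theta=(1+\alpha-r)_++(1+\beta-r)_+-1\le\max\{0,1+\gamma-2r\}<1-s .$$
Hence
$$L_h\omega(t)\ge\Big(\frac\rho s-\frac{1-\rho}{1-s}\Big)t^{1-s}-CNt^\theta=\frac{\rho-s}{s(1-s)}\,t^{1-s}-CNt^\theta .$$
Choose $R>1$ so that the right hand side is positive for $t\ge R$.

Suppose that $U_g$ is negative somewhere. The quotient $-U_g/U_\omega$ is nonpositive on $(0,R]$ and tends to $0$ at infinity. It therefore attains a maximum $\epsilon>0$ at some $t>R$. Then $U_{g+\epsilon\omega}\ge0$, with equality at $t$. Lemma \ref{touch} gives
$$0\ge L_h(g+\epsilon\omega)(t)=\epsilon L_h\omega(t)>0,$$
which is impossible. $\Box$

\subsection{Comparison of profiles and the end of the proof.}

\begin{prop}\label{comp}
Let $f$ and $\tilde f$ be profiles with $U_f>U_{\tilde f}$ on some interval $(0,\delta]$. Then $U_f\ge U_{\tilde f}$ on $(0,\infty)$.
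\end{prop}

\noindent{\bf Proof of Proposition \ref{comp}:} For $\lambda\ge1$ set
$$g_\lambda=f-\tilde f^\lambda,\qquad h_\lambda=\tfrac12(f+\tilde f^\lambda),\qquad W_\lambda=U_{g_\lambda}.$$
By Lemma \ref{mono}, $W_\lambda(x)$ is jointly continuous, $W_\lambda=o(x^{-s})$ at infinity, and
\begin{equation}\label{nearzero}
W_\lambda\ge W_1>0\quad\mbox{on }(0,\delta]\quad\mbox{for all }\lambda\ge1 .
\end{equation}
By (\ref{unif}) and (\ref{diff}), Lemma \ref{infty} applies to all the pairs $(g_\lambda,h_\lambda)$ with one and the same $R$. We may assume $\delta<R$. Consider the closed set
$$\Sigma=\{\lambda\ge1;\ W_\lambda\ge0\mbox{ on }(0,\infty)\}.$$
By (\ref{nearzero}) and Lemma \ref{infty}, $\lambda\in\Sigma$ as soon as $W_\lambda\ge0$ on $[\delta,R]$. As $\lambda\to\infty$, $W_\lambda\to U_f>0$ uniformly on this interval. So $\Sigma$ is not empty.

We claim that $W_\lambda>0$ everywhere if $\lambda\in\Sigma$. Otherwise, by (\ref{nearzero}), $W_\lambda$ has a smallest zero $t$. By Lemma \ref{pre1}, $h_\lambda$ is positive on a subset of $(0,t)$ of positive measure. Lemma \ref{touch} then gives the contradiction
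$$0=L_{h_\lambda}g_\lambda(t)\le-\int_0^t(t-y)K(t-y,y)W_\lambda(t-y)h_\lambda(y)dy<0 .$$
This proves the claim. Strict positivity on $[\delta,R]$ persists for nearby $\lambda$, so $\Sigma$ is open in $[1,\infty)$. Therefore $\Sigma=[1,\infty)$, and in particular $W_1\ge0$. $\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{thm1}:} The functions $x^\gamma U_{f_1}$ and $x^\gamma U_{f_2}$ are continuous, positive and tend to $0$ at infinity, so they have a common value. By Lemma \ref{mono} this means that
$$U_{f_1}(x_0)=U_{f_2^{\lambda_0}}(x_0)\quad\mbox{for some } x_0,\lambda_0>0 .$$
Let $\lambda$ be different from the exceptional value in Lemma \ref{origin}. By that lemma and Proposition \ref{comp}, the function $U_{f_1}-U_{f_2^\lambda}$ does not change sign on $(0,\infty)$. Its value at $x_0$ is positive if $\lambda>\lambda_0$ and negative if $\lambda<\lambda_0$. Letting $\lambda\to\lambda_0$ from both sides, we obtain $U_g\equiv0$ for $g=f_1-f_2^{\lambda_0}$.

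By (\ref{orth}), $\int_t^\infty z^qg\,dz=0$ for all $t>0$. Hence $g=0$ a.e. The statement about the mass follows from (\ref{mom}), since $\gamma\ne1$. $\Box$

\section{Proof of Theorem \ref{thm2}}

Suppose that $K$ is a sum of terms $x^ky^{\gamma-k}$. Since $Sx^k=(k-p)(k-q)x^k$, the two inequalities in $(H2)$ hold if every exponent $k$ that occurs satisfies
\begin{equation}\label{crit}
k\notin(p,q),\qquad 1+2k\ge p+q .
\end{equation}
The kernels in (1), (2) and (3) satisfy $(H3)$(a).

\medskip
(1) Here $(H1)$ holds with $\alpha=-b$, $\beta=a$, $\gamma=a-b$, and the exponents are $-b,0,\gamma,a$. Take $p=\min\{\gamma,0\}$ and $q=\max\{\gamma,0\}$. Then $-b\le p\le q\le a$ and $1-2b-(p+q)=1-a-b\ge0$. So (\ref{crit}) holds.

\medskip
(2) Here $(H1)$ holds with $\alpha=-1/2$, $\beta=2/3$, $\gamma=1/6$. Take $p=-1/6$ and $q=1/6$. With $u=\log(x/y)$ we have
$$\ell(u):=\frac{x\partial_xK}K=\frac1{12}+\frac13\tanh\frac u6+\frac14\tanh\frac u2,\qquad\frac{SK}K=\ell'+\ell^2-\frac1{36}.$$
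The second inequality in $(H2)$ follows from $\ell>-1/2$. For the first, note that $\ell'>0$ and let $T=|\tanh(u/2)|$. If $T\le3/4$, then
$$\ell'\ge\frac{1-T^2}8\ge\frac7{128}>\frac1{36}.$$
If $T>3/4$, we use $|\tanh(u/6)|\ge T/3$ to obtain
$$|\ell|\ge\frac{13}{36}\,T-\frac1{12}>\frac3{16}>\frac16 .$$
In both cases $SK>0$.

\medskip
(3) If $-1\le\alpha<0\le\beta<1$, take $p=\alpha$ and $q=\max\{\gamma,0\}\le\beta$. Then $1+2\alpha-(p+q)=\min\{1+\alpha,1-\beta\}\ge0$. If $\alpha\le\beta<0$ and $\beta\le1+2\alpha$, take $p=\beta$ and $q=0$. In both cases (\ref{crit}) holds for $k=\alpha$ and $k=\beta$.

\medskip
(4) Since $\gamma/a\le1$, we have $\max\{x,y\}^\gamma\le K\le x^\gamma+y^\gamma$. This gives $(H1)$ with $\alpha=0$, $\beta=\gamma$, and $(H3)$(b) with $(p,q)=(0,\gamma)$. Finally $\partial_xK>0$ and
$$SK=-xy\,\partial_x\partial_yK=\gamma(a-\gamma)x^ay^a(x^a+y^a)^{\gamma/a-2}\ge0,$$
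so $(H2)$ holds. $\Box$

\section{Uniqueness theorem for product kernels}

To prove Theorem \ref{thm3} we compute the sign of one integral in two ways. The first uses the monotonicity of a coefficient together with a zero at the origin, a device familiar from Frank-Lenzmann-Silvestre \cite{FLS}. The second uses the Mellin transform, as in the weighted inequalities of C\'ordoba-C\'ordoba-Fontelos \cite{CCF}.

We normalize $K=2(xy)^\alpha$. For $a\in\{0,\alpha\}$ and $\xi>0$ let
$$m_a[g](\xi)=\int_0^\infty x^a\,\frac{1-e^{-\xi x}}{\xi}\,g(x)dx .$$
This is the Laplace transform of the tail integral $t\mapsto\int_t^\infty x^ag\,dx$.

\begin{lem}\label{mellin}
Let $0<\alpha<1/2$ and let $g$ be real with $\int_0^\infty(x+x^{(3+\alpha)/2})|g|\,dx<\infty$. Then
$$\int_0^\infty m_0[g]'(\xi)\,m_\alpha[g]'(\xi)\,d\xi\ge0 .$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{mellin}:} Let $E(z)=\int_0^1te^{-tz}dt$. Then
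$$-m_a[g]'(\xi)=\int_0^\infty x^{2+a}E(\xi x)g(x)dx,\qquad\int_0^\infty z^{u-1}E(z)dz=\frac{\Gamma(u)}{2-u},$$
where $0<\operatorname{Re}u<2$. The two functions
$$-\xi^{(1-\alpha)/2}m_0[g]'(\xi)\quad\mbox{and}\quad-\xi^{(1+\alpha)/2}m_\alpha[g]'(\xi)$$
are multiplicative convolutions of the finite measure $x^{(3+\alpha)/2}g\,dx$ with the functions $z^{(1\mp\alpha)/2}E(z)$, which lie in $L^1\cap L^2(dz/z)$. Plancherel's theorem in $\log\xi$ and the formula $\Gamma(u)\Gamma(1-u)=\pi/\sin\pi u$ give
$$\int_0^\infty m_0[g]'\,m_\alpha[g]'\,d\xi=\frac12\int_{\mathbb R}\operatorname{Re}\frac{1}{(2-u)(1+u)\sin\pi u}\ \Big|\int_0^\infty x^{2-u}g\,dx\Big|^2d\tau,$$
where $u=\frac{1-\alpha}2+i\tau$. Now
\begin{align*}
(2-u)(1+u)&=\frac{9-\alpha^2}4+\tau^2+i\alpha\tau,\\
\sin\pi u&=\cos\frac{\pi\alpha}2\cosh\pi\tau+i\sin\frac{\pi\alpha}2\sinh\pi\tau .
\end{align*}
Both numbers have argument in $(-\pi/4,\pi/4)$. The real part in the integral is therefore positive. $\Box$

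\medskip

\noindent{\bf Proof of Theorem \ref{thm3}:} Let $f$ be a profile of finite mass. Suppose that $M_k(f)<\infty$ for some $k\in[1,1+\alpha]$. By (\ref{integ}), (\ref{Lambd}) and $\min\{x,t\}\le x^{k-\alpha}t^{1+\alpha-k}$,
$$F(t)\le t^{-2}\Big(\int_0^\infty x^\alpha\min\{x,t\}f\,dx\Big)^2\le M_k(f)^2\,t^{2\alpha-2k}.$$
So $M_j(f)<\infty$ for $1\le j<2k-2\alpha$. We start from $k=1$ and note that $2k-2\alpha\ge k+(1-2\alpha)$. After finitely many steps we reach $k=1+\alpha$. Hence $M_j(f)<\infty$ for all $1\le j<2$.

By the description of $\Lambda_t$ as a length, (\ref{integ}) reads
$$tF(t)=\int_0^tF_\alpha(\tau)F_\alpha(t-\tau)d\tau,\qquad F_\alpha(t):=\int_t^\infty x^\alpha f\,dx .$$
Taking Laplace transforms we get $-m_0[f]'=m_\alpha[f]^2$.

Let $f_1,f_2$ be two profiles of finite mass. Since $1+\alpha\ne\gamma$, we may rescale $f_2$ so that $M_{1+\alpha}(f_1)=M_{1+\alpha}(f_2)$. Set
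$$g=f_1-f_2,\qquad w=m_\alpha[g],\qquad V=m_\alpha[f_1+f_2].$$
Then $-m_0[g]'=Vw$ and $w(0+)=0$. The function $V$ is bounded, $V'<0$ and $V(\infty)=0$. Also $|w|\le V$ and $|w'|\le-V'$. Lemma \ref{mellin} and an integration by parts give
$$0\le\int_0^\infty m_0[g]'\,w'\,d\xi=-\int_0^\infty Vww'\,d\xi=\frac12\int_0^\infty V'w^2\,d\xi .$$
Hence $w\equiv0$. The Laplace transform is injective, so $f_1=f_2$ a.e. $\Box$

\section{Appendix}

\noindent{\bf Proof of Lemma \ref{pre1}:} Multiply (\ref{main}) by $tx^{-2}$ and integrate over $x>t$. We have $t\int_{\max\{y,t\}}^\infty x^{-2}dx=\min\{y,t\}/y$, so Tonelli's theorem gives
\begin{align*}
tF(t)={}&(1-\rho)\big(B(t)+tF(t)\big)\\
&+\iint\Big(\min\{y,t\}-\frac y{y+z}\min\{y+z,t\}\Big)K(y,z)f(y)f(z)\,dydz .
\end{align*}
The last integrand is nonnegative. Symmetrizing it in $y$ and $z$ yields (\ref{integ}).

Suppose that $F$ has a zero and let $t>0$ be the smallest one. Then the left hand side of (\ref{integ}) is nonpositive. The right hand side is positive, because $\int_{t/2}^tf\,dx>0$ and $\Lambda_t>0$ on $(t/2,t)^2$. Hence $F>0$.

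Suppose that $B$ has a positive zero and let $t_0$ be the largest one. Then $f=0$ a.e. on $(0,t_0)$. By $(H1)$ and (\ref{class}), $\int_0^\infty K(y,z)f(z)dz$ is bounded for $y\in[t_0,t_0+1]$. So (\ref{main}) gives $B'\le CB$ a.e. on this interval. Gronwall's inequality yields $B(t_0+1)=0$, contrary to the choice of $t_0$. $\Box$

\medskip

\noindent{\bf Proof of Lemma \ref{pre2}:} By (\ref{main}), for a.e. $t$,
\begin{equation}\label{lower}
tB'(t)\ge\big(1-\rho+\nu(t)\big)B(t),\qquad\nu(t):=\inf_{0<y\le t}\int_t^\infty K(y,z)f(z)dz .
\end{equation}
If $N<1-\rho+\liminf_{t\to0}\nu(t)$, then $t^{-N}B$ is nondecreasing near $0$, so $B=O(t^N)$. Summing over dyadic intervals we get
\begin{equation}\label{negmom}
\int_0^1x^kf\,dx<\infty\quad\mbox{for all } k>\rho-\liminf_{t\to0}\nu(t).
\end{equation}

(a) As $y\to0$, $K(y,z)=z^\gamma K(y/z,1)\to\infty$ uniformly for $z$ in compact subsets of $(0,\infty)$. So $\nu(t)\to\infty$, and (\ref{negmom}) is the assertion.

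(b) By symmetry and homogeneity,
\begin{equation}\label{Kb}
K(y,z)\le y^\gamma+z^\gamma\ \mbox{ for all } y,z,\qquad K(y,z)\ge z^\gamma-Cy^\eta z^{\gamma-\eta}\ \mbox{ for } y\le z .
\end{equation}
We write $M_k=M_k(f)$. Restricting the integral in $\nu(t)$ to compact sets, we see that $\liminf_{t\to0}\nu(t)\ge M_\gamma$. If $M_\gamma$ were infinite, (\ref{negmom}) and (\ref{class}) would make it finite. Hence $M_\gamma<\infty$, and $M_k<\infty$ for $1-\kappa<k\le\gamma$.

Let $A(t)=B(t)+tF(t)=\int_0^\infty\min\{x,t\}f\,dx$, so that $A'=F$. From (\ref{integ}), (\ref{Kb}) and $\Lambda_t(x,y)\le\min\{x,t\}$ we obtain
$$tA'(t)\le(1-\rho)A(t)+M_\gamma A(t)=\kappa A(t).$$
Thus $A(t)\ge A(1)t^\kappa$ for $t\le1$. On the other hand $t^{\gamma-1}\min\{x,t\}\le x^\gamma$, so $t^{\gamma-1}A(t)\to0$ as $t\to0$ by dominated convergence. This proves $\kappa>1-\gamma$. After decreasing $\eta$ we may assume that $\eta<\gamma$ and $M_{\gamma-\eta}<\infty$.

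Now (\ref{Kb}) gives $\nu(t)\ge M_\gamma-C_1t^\eta$ for some $C_1$. By (\ref{lower}) the function $t^{-\kappa}B(t)\exp(C_1t^\eta/\eta)$ is nondecreasing. Therefore
$$c_0:=\lim_{t\to0}t^{-\kappa}B(t)\in[0,\infty)$$
exists. To see that $c_0>0$, we use the upper bound of (\ref{Kb}) in (\ref{main}):
$$xB'(x)\le\kappa B(x)+\int_0^xy^{1+\gamma}f(y)F(x-y)dy .$$
Let $P(t)=\int_0^tB\,dx$. We integrate over $(0,t)$ and use $A(t)\le M_{\gamma-\eta}t^{1-\gamma+\eta}$ to get
$$tP'(t)-P(t)\le\kappa P(t)+t^\gamma A(t)B(t)\le\kappa P(t)+M_{\gamma-\eta}\,t^{1+\eta}P'(t).$$
So $tP'\le(1+\kappa+Ct^\eta)P$ for small $t$. This gives $P(t)\ge ct^{1+\kappa}$ near $0$ with $c>0$, and hence $c_0>0$.

Finally, for $t<1$,
$$F(t)=F(1)+B(1)-\frac{B(t)}t+\int_t^1\frac{B(x)}{x^2}dx .$$
As $t\to0$ we obtain $F(t)\sim\frac{\kappa c_0}{1-\kappa}t^{\kappa-1}$ if $\kappa<1$, and $F(t)\sim c_0\log(1/t)$ if $\kappa=1$. If $\kappa>1$, then $F(t)\to M_0\in(0,\infty)$. $\Box$

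\begin{thebibliography}{99}

\bibitem{BLL} J. Banasiak, W. Lamb and Ph. Lauren\c{c}ot, Analytic Methods for Coagulation-Fragmentation Models, Vols. I and II, CRC Press, 2019.

\bibitem{BN} H. Berestycki and L. Nirenberg, On the method of moving planes and the sliding method, Bol. Soc. Brasil. Mat. 22 (1991), 1--37.

\bibitem{CM} J. A. Ca\~nizo and S. Mischler, Regularity, local behavior and partial uniqueness for self-similar profiles of Smoluchowski's coagulation equation, Rev. Mat. Iberoam. 27 (2011), 803--839.

\bibitem{CT} J. A. Ca\~nizo and S. Throm, The scaling hypothesis for Smoluchowski's coagulation equation with bounded perturbations of the constant kernel, J. Differential Equations 270 (2021), 285--342.

\bibitem{CCF} A. C\'ordoba, D. C\'ordoba and M. A. Fontelos, Formation of singularities for a transport equation with nonlocal velocity, Ann. of Math. 162 (2005), 1377--1389.

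\bibitem{DE} P. G. J. van Dongen and M. H. Ernst, Scaling solutions of Smoluchowski's coagulation equation, J. Stat. Phys. 50 (1988), 295--329.

\bibitem{EM} M. Escobedo and S. Mischler, Dust and self-similarity for the Smoluchowski coagulation equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23 (2006), 331--362.

\bibitem{EMR} M. Escobedo, S. Mischler and M. Rodriguez Ricard, On self-similarity and stationary problem for fragmentation and coagulation models, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005), 99--125.

\bibitem{FL1} N. Fournier and Ph. Lauren\c{c}ot, Existence of self-similar solutions to Smoluchowski's coagulation equation, Comm. Math. Phys. 256 (2005), 589--609.

\bibitem{FL2} N. Fournier and Ph. Lauren\c{c}ot, Local properties of self-similar solutions to Smoluchowski's coagulation equation with sum kernels, Proc. Roy. Soc. Edinburgh Sect. A 136 (2006), 485--508.

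\bibitem{FL3} N. Fournier and Ph. Lauren\c{c}ot, Well-posedness of Smoluchowski's coagulation equation for a class of homogeneous kernels, J. Funct. Anal. 233 (2006), 351--379.

\bibitem{FLS} R. L. Frank, E. Lenzmann and L. Silvestre, Uniqueness of radial solutions for the fractional Laplacian, Comm. Pure Appl. Math. 69 (2016), 1671--1726.

\bibitem{FW} S. K. Friedlander and C. S. Wang, The self-preserving particle size distribution for coagulation by Brownian motion, J. Colloid Interface Sci. 22 (1966), 126--132.

\bibitem{KS} S. Karlin and W. J. Studden, Tchebycheff Systems: With Applications in Analysis and Statistics, Interscience, 1966.

\bibitem{LFPH} F. S. Lai, S. K. Friedlander, J. Pich and G. M. Hidy, The self-preserving particle size distribution for Brownian coagulation in the free-molecule regime, J. Colloid Interface Sci. 39 (1972), 395--405.

\bibitem{Lau} Ph. Lauren\c{c}ot, Uniqueness of mass-conserving self-similar solutions to Smoluchowski's coagulation equation with inverse power law kernels, J. Stat. Phys. 171 (2018), 484--492.

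\bibitem{Ley} F. Leyvraz, Scaling theory and exactly solved models in the kinetics of irreversible aggregation, Phys. Rep. 383 (2003), 95--212.

\bibitem{LZ0} C. S. Lin and L. Zhang, Profile of bubbling solutions to a Liouville system, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 117--143.

\bibitem{LZ} C. S. Lin and L. Zhang, Classification of radial solutions to Liouville systems with singularities, Discrete Contin. Dyn. Syst. 34 (2014), 2617--2637.

\bibitem{MNV} J. B. McLeod, B. Niethammer and J. J. L. Vel\'azquez, Asymptotics of self-similar solutions to coagulation equations with product kernel, J. Stat. Phys. 144 (2011), 76--100.

\bibitem{MP} G. Menon and R. L. Pego, Approach to self-similarity in Smoluchowski's coagulation equations, Comm. Pure Appl. Math. 57 (2004), 1197--1232.

\bibitem{NTV1} B. Niethammer, S. Throm and J. J. L. Vel\'azquez, A uniqueness result for self-similar profiles to Smoluchowski's coagulation equation revisited, J. Stat. Phys. 164 (2016), 399--409.

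\bibitem{NTV2} B. Niethammer, S. Throm and J. J. L. Vel\'azquez, Self-similar solutions with fat tails for Smoluchowski's coagulation equation with singular kernels, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1223--1257.

\bibitem{Smo} M. von Smoluchowski, Versuch einer mathematischen Theorie der Koagulationskinetik kolloider L\"osungen, Z. Phys. Chem. 92 (1917), 129--168.

\bibitem{T1} S. Throm, Stability and uniqueness of self-similar profiles in $L^1$ spaces for perturbations of the constant kernel in Smoluchowski's coagulation equation, Comm. Math. Phys. 383 (2021), 1361--1407.

\bibitem{T2} S. Throm, Uniqueness of fat-tailed self-similar profiles to Smoluchowski's coagulation equation for a perturbation of the constant kernel, Mem. Amer. Math. Soc. 271 (2021), no. 1328.

\end{thebibliography}
\end{document}
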